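# Learning Markov Random Fields at Every Temperature: Optimal Risk in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Estimation of a binary Markov random field in Kullback–Leibler (KL) divergence from $n$ independent samples is studied. A polynomial-time algorithm is given that removes weak interactions by thresholding and refits the others through nearly unbiased corrections. For models of bounded width with $k$ free parameters, at most $\Delta$ of which involve any one variable, its risk is shown to be $O_p(k/n)$ once $n$ exceeds a constant multiple of $k+\Delta^2$. No mixing, correlation decay or sign condition is imposed. In particular, bounded-width Ising models on $d$ variables with an unknown graph are learned to divergence $\varepsilon$ from $O(d^2/\varepsilon)$ samples. If the degree is bounded and the couplings are bounded away from zero, $O(d/\varepsilon)$ samples suffice. Both bounds are optimal up to constant factors.

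## 1. Introduction

Markov random fields describe a joint distribution through local interactions. They are used in statistical physics, image analysis and biology. A fitted model is often used to compute probabilities of events that involve many variables. For this purpose, recovering the graph is not enough. The fitted distribution must be close to the true one as a whole.

When the number of variables $d$ is large, one hopes to achieve this with a sample size proportional to the number of parameters. For forests, Tan, Anandkumar and Willsky (2011) gave a simple procedure that comes close. They discard the edges whose empirical mutual information falls below a vanishing threshold, and they fit the remaining edges by maximum likelihood. Their analysis uses the fact that information measures are locally quadratic, so that an absent edge has empirical strength of order $1/n$. They obtain risk $O_p(d\log d/n^{1-\gamma})$ for every $\gamma>0$.

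On graphs with cycles the refitting step breaks down, because the likelihood contains an intractable partition function. Local methods such as pseudo-likelihood avoid the partition function and estimate each coefficient well. At low temperature, however, small errors in many coefficients can add up and change the relative weights of the phases. It has remained open whether an efficient estimator can attain the minimax rate for all models of bounded width.

We answer this question affirmatively for Ising models. We supply a refitting step whose errors cancel across the graph. To adapt to an unknown sparse structure, we precede it with a vanishing threshold, as in Tan et al. (2011).

### 1.1 Main Contributions

There are three results. The first concerns a given family of $k$ candidate interactions, with at most $\Delta$ at each variable. We prove that the algorithm $\mathsf{ISThres}$ has risk $O_p(k/n)$ when $n\gtrsim k+\Delta^2$. The constants depend only on the width and the order of the interactions.

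The second result takes the family of all single variables and all pairs. It shows that $O(d^2/\varepsilon)$ samples suffice for every Ising model of bounded width. The graph is unknown, and the couplings may be arbitrarily weak.

The third result shows that thresholding lets the algorithm adapt to an unknown sparse structure. The risk is then $O_p(d/n)$ for bounded-degree models whose interactions are bounded away from zero.

The table compares sample sizes for total variation error $\sqrt\varepsilon$, which is implied by KL divergence $\varepsilon$. It lists the best polynomial-time bounds known to us that hold at every temperature, with logarithmic factors omitted.

| Ising models of bounded width | Earlier | This paper | Lower bound |
|---|---|---|---|
| Unknown graph, no other assumption | $d^3/\varepsilon$ | $d^2/\varepsilon$ | $d^2/\varepsilon$ |
| Known graph of bounded degree | $d^2/\varepsilon$ | $d/\varepsilon$ | $d/\varepsilon$ |
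| Unknown graph of bounded degree, couplings bounded away from zero | $d^2/\varepsilon$ | $d/\varepsilon$ | $d/\varepsilon$ |

### 1.2 Related Work

Devroye, Mehrabian and Reddad (2020) determined the minimax total variation rate for Ising models on a given graph. Their estimator takes exponential time. For trees, Bhattacharyya et al. (2021) and Daskalakis and Pan (2021) showed that the algorithm of Chow and Liu (1968) is essentially optimal. For general graphs, computing parameters from the sufficient statistics is intractable (Bresler, Gamarnik and Shah, 2014; Montanari, 2015).

Efficient recovery of the graph and of individual coefficients is well developed. See Bresler (2015), Vuffray et al. (2016), Klivans and Meka (2017), and Vuffray, Misra and Lokhov (2020). Summing entrywise errors over a sparse graph gives the $d^2/\varepsilon$ entries in the table. Abbeel, Koller and Ng (2006) obtained polynomial KL guarantees for factor graphs by a similar summation.

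Sharper guarantees for local estimators have relied on further properties of the distribution. Koehler, Heckett and Risteski (2023) related the efficiency of score matching and pseudo-likelihood to functional inequalities. The work closest to ours is that of Daskalakis, Kandiros and Yao (2025), who analyze pseudo-likelihood in total variation. They obtain optimal or nearly optimal rates under a modified log-Sobolev inequality or an additional regularity condition. For general bounded width, their bound is of order $d^3/\varepsilon$.

Several of our tools are borrowed. The loss function is the interaction screening loss of Vuffray et al. (2016), and our structure recovery step is a standard penalized version of it. Correcting a preliminary estimate with fresh data goes back to Le Cam's one-step method (van der Vaart, 1998, Ch. 5). Lemma 6 is in the spirit of Chatterjee's (2007) bound on the pseudo-likelihood score. Variance lower bounds related to Lemma 7 were proved by Dagan et al. (2021) with a different method. The lower bound follows Devroye et al. (2020). What is new is the refitting guarantee, which rests on controlling the error of the estimated energy separately at every configuration.

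### 1.3 Organization of Paper

Section 2 fixes notation and Section 3 describes the algorithm. Section 4 bounds the risk for a given family of interactions. Section 5 treats an unknown sparse family and gives the lower bound. Section 6 lists the remaining questions. The main proofs are in the appendices.

## 2. Preliminaries and Problem Formulation

For $I\subseteq\{1,\dots,d\}$ let $\chi_I(x)=\prod_{i\in I}x_i$. We identify a function $g$ on $\{-1,1\}^d$ with its multilinear polynomial $\sum_S g[S]\chi_S$, and we set $|g|_1=\sum_S|g[S]|$. Partial derivatives are written $\partial_j$, and $\partial_S=\prod_{j\in S}\partial_j$.

A *Markov random field of order $r$* is a distribution on $\{-1,1\}^d$ of the form
$$P(x)\propto e^{H(x)},\qquad H=\sum_{1\le|I|\le r}\theta_I\chi_I .$$
Its *width* is $\max_i\sum_{I\ni i}|\theta_I|$. Ising models with external fields are the case $r=2$. A bound on the width may be any constant, so it allows models far below the critical temperature.

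An *interaction family* $\mathcal I$ is a collection of nonempty sets of size at most $r$ that contains every singleton and is closed under taking nonempty subsets. Put
$$k=|\mathcal I|,\qquad \Delta_i=|\{I\in\mathcal I:i\in I\}|,\qquad \Delta=\max_i\Delta_i .$$
Then $d\le k$ and $\sum_i\Delta_i\le rk$. For an Ising model on a graph, $k$ counts nodes and edges, and $\Delta$ is one more than the maximum degree. Let $\mathcal M(\mathcal I,\lambda)$ be the set of models of width at most $\lambda$ with $\theta_I=0$ for all $I\notin\mathcal I$.

The *local field* at $i$ is $h_i=\partial_iH$. It satisfies $|h_i|_1\le\lambda$ and lies in the $\Delta_i$-dimensional space
$$\mathcal V_i=\operatorname{span}\{\chi_{I\setminus\{i\}}:i\in I\in\mathcal I\}.$$
Since $P(x_i\mid x_{-i})=e^{x_ih_i}/(2\cosh h_i)$, every function $u$ of $x_{-i}$ satisfies
$$\mathbb E\big[X_ie^{-X_iu}\mid X_{-i}\big]=\frac{\sinh(h_i-u)}{\cosh h_i}.\tag{1}$$
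Thus the *score* $s_i=x_ie^{-x_ih_i}$ has conditional mean zero. Also $\mathbb E[X_is_i\mid X_{-i}]=1/\cosh h_i$.

We write $\|g\|$ and $\|g\|_6$ for the norms of $L^2(P)$ and $L^6(P)$. We write $\|g\|_\infty$ for the maximum of $|g|$ on the solid cube $[-1,1]^d$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $\lambda$ and $r$, and they may change from line to line.

### 2.1 Problem Statement

We observe $n$ independent samples from $P\in\mathcal M(\mathcal I,\lambda)$. The numbers $\lambda$ and $r$ are known, and the family $\mathcal I$ may or may not be known. The task is to compute, in polynomial time, the coefficients of a model $Q$ with small *risk* $D(P\|Q)$. We do not ask for the partition function of $Q$ or for a sampler.

## 3. The Learning Algorithm: $\mathsf{ISThres}$

The name stands for *interaction screening with thresholding*. Besides the samples, the inputs are a confidence parameter $q\ge2$ and a threshold $\eta_n\ge0$. Define
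$$\rho=1-\frac1{8\cosh\lambda},\qquad \gamma=\rho^{1/20},\qquad m=\Big\lfloor\frac{(1-\gamma)n}{8}\Big\rfloor,\qquad T=\Big\lfloor\frac{\log m}{10\log(1/\gamma)}\Big\rfloor .$$
Form disjoint batches labeled $A,0,1,\dots,T$. Batches $A$ and $0$ have size $m$, and batch $t\ge1$ has size $m_t=\lceil m\gamma^{T-t}\rceil$. Together they use at most $n$ samples. Let $\widehat{\mathbb E}_t$ denote the average over batch $t$.

1. For each $i$, minimize
$$\widehat{\mathbb E}_A\big[e^{-X_ig}\big]+\tau|g|_w$$
to within $\tau^2$, over polynomials $g$ in $x_{-i}$ of degree less than $r$ with $|g|_1\le\lambda$. Here
$$|g|_w=\sum_S2^{(r+3)|S|}|g[S]|,\qquad \tau=4e^\lambda\sqrt{2(2r\log d+q+2)/m}.$$
Call the result $\tilde h_i$.

2. For each $I$ with $1\le|I|\le r$, put $\tilde\theta_I=\tilde h_i[I\setminus\{i\}]$, where $i=\min I$. Let $\widehat{\mathcal I}$ be the smallest interaction family that contains every $I$ with $\tilde\theta_I^2\ge\eta_n$. Form the spaces $\mathcal V_i$ from this family.

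3. For each $i$, let $\hat h_i^0$ minimize $\widehat{\mathbb E}_0[e^{-X_ig}]$ to within $1/m$ over $g\in\mathcal V_i$ with $|g|_1\le\lambda$. Equip $\mathcal V_i$ with the form $\langle g,g'\rangle_0=\widehat{\mathbb E}_0[gg']$. If this form is singular, output the uniform distribution.

4. For $t=1,\dots,T$ and each $i$, set
$$s_i^t=x_i\exp\big(-x_i\operatorname{clip}(\hat h_i^{t-1})\big),$$
where clip truncates to $[-\lambda-1,\lambda+1]$. Define $\hat h_i^t\in\mathcal V_i$ by
$$\langle\hat h_i^t-\hat h_i^{t-1},g\rangle_0=\tfrac12\,\widehat{\mathbb E}_t[s_i^tg]\qquad\text{for all }g\in\mathcal V_i.\tag{2}$$

5. Output the model $Q$ with coefficients
$$\hat\theta_I=\frac1{|I|}\sum_{i\in I}\hat h_i^T[I\setminus\{i\}],\qquad I\in\widehat{\mathcal I}.$$

Steps 1 and 2 select the structure, and Steps 3–5 refit it. If a family $\mathcal I$ is given, we skip the first two steps and take $\widehat{\mathcal I}=\mathcal I$. The choice $\eta_n=0$ retains all sets of size at most $r$.

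**Proposition 1 (Running Time).** *For fixed $\lambda$ and $r$, $\mathsf{ISThres}$ uses a number of real arithmetic operations polynomial in $n$, $d$ and $q$.*

*Proof.* Steps 1 and 3 minimize convex functions of at most $d^{r-1}$ variables over an $\ell_1$ ball. The Lipschitz constants and inverse accuracies are polynomially bounded, so the projected subgradient method applies. Step 4 solves $dT=O(d\log n)$ linear systems. ∎

## 4. Risk for a Given Interaction Family

In this section the algorithm is given a family that contains all true interactions. The family may also contain any number of absent or very weak ones.

### 4.1 Rate of the Risk

**Theorem 2 (Risk at Every Temperature).** *There is a constant $C=C(\lambda,r)$ with the following property. Let $P\in\mathcal M(\mathcal I,\lambda)$, let $2\le q\le n^{1/20}$, and suppose that*
$$n\ge Cq\,(k+\Delta^2).$$
*Then, with probability at least $1-3e^{-q}$, the output of Steps 3–5 run with $\mathcal I$ satisfies*
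$$D(P\|Q)\le\frac{Cqk}{n}.$$

The proof is in Appendix B. For the complete family with $r=2$ we have $k=d(d+1)/2$ and $\Delta=d$. Taking $q=4$ and applying Pinsker's inequality gives the following.

**Corollary 3 (Ising Models of Bounded Width).** *Let $P$ be any Ising model on $d$ variables of width at most $\lambda$, and let $0<\varepsilon<1$. Given $n\ge C(\lambda)d^2/\varepsilon$ samples, $\mathsf{ISThres}$ with $\eta_n=0$ outputs an Ising model $Q$ such that, with probability at least $0.9$,*
$$D(P\|Q)\le\varepsilon\qquad\text{and}\qquad d_{\rm TV}(P,Q)\le\sqrt{\varepsilon/2}.$$

### 4.2 Interpretation of Result

The rate $k/n$ is the one expected of maximum likelihood. Theorem 2 shows that a local procedure attains it. Since $\Delta^2\le 2k$ for an Ising model on a regular graph, the term $\Delta^2$ costs nothing in that case.

The theorem cannot be deduced from the sizes of the coefficient errors alone. Consider a ferromagnet with two phases of opposite magnetization. Adding $n^{-1/2}$ to every external field changes the log-odds of the phases by order $d/\sqrt n$. For $n\ge d^2$, this costs a divergence of order $d^2/n$. Errors of the same size with independent signs cost only order $d/n$. The proof must therefore show that the errors cancel.

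It is also not enough to estimate $H$ well on typical configurations. A phase with exponentially small probability under $P$ is never observed, yet it could dominate $Q$.

### 4.3 Proof Idea

Let $f=\widehat H-H$ be the error in the energy, so that $Q\propto Pe^f$. Then
$$D(P\|Q)=\log\mathbb E_Pe^f-\mathbb E_Pf\le\tfrac12\,\mathbb E_P\big[f^2e^{|f|}\big].\tag{3}$$
We bound the right side by exchanging the expectation over configurations with the expectation over the data. This requires showing that, at *each fixed configuration* $y$, the random variable $f(y)$ has size $\sqrt{k/n}$ and exponential tails, up to a uniformly small remainder. Three facts give this.

1. The scores of different variables are almost orthogonal at every temperature (Lemma 6). The variances from different nodes therefore add.
2. A function in $\mathcal V_i$ is bounded everywhere by $C\sqrt{\Delta_i}$ times its $L^2(P)$ norm (Lemma 7). A rare configuration is therefore no harder than a typical one.
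3. The right side of (1) is odd in $h_i-u$. A correction made with fresh data therefore has no quadratic bias, and the cubic bias is small enough to be summed over all nodes.

## 5. High-Dimensional Consistency with Unknown Structure

We now let the threshold choose the family. Let $\mathcal I_P$ be the smallest interaction family that contains every $I$ with $\theta_I\ne0$. Let $\theta_{\min}$ be the smallest value of $|\theta_I|$ among the maximal members of $\mathcal I_P$ of size at least two. If there are none, put $\theta_{\min}=\infty$.

### 5.1 Scaling Law

**Theorem 4 (Structure and Risk).** *Let $P$ have order $r$ and width at most $\lambda$, and let $k$ and $\Delta$ refer to $\mathcal I_P$. There is a constant $C=C(\lambda,r)$ such that, if $2\le q\le n^{1/20}$ and*
$$\frac{C\Delta^2(q+\log d)}{n}\le\eta_n\le\min\Big\{1,\frac{\theta_{\min}^2}4\Big\},\tag{4}$$
*then $\widehat{\mathcal I}=\mathcal I_P$ with probability at least $1-e^{-q}$. If also $n\ge Cqk$, then $D(P\|Q)\le Cqk/n$ with probability at least $1-4e^{-q}$.*

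Condition (4) places the threshold between the noise level and the weakest signal, as in Tan et al. (2011). The choice $\eta_n=n^{-\beta}$ with $0<\beta<1$ needs no knowledge of $\Delta$ or $\theta_{\min}$. If $\Delta$ is bounded and $\theta_{\min}$ is bounded away from zero, it gives risk $O_p(d/n)$ for $n\ge C'd$, where $C'$ also depends on these bounds and on $\beta$.

### 5.2 Lower Bounds on Sample Complexity

The next result is the lower bound of Devroye et al. (2020), stated with an explicit restriction on the width. Appendix D includes a short proof.

**Theorem 5 (Converse).** *There is a universal constant $c>0$ with the following property. Let $r=2$, $k\ge100$ and $0<\varepsilon\le c\min\{1,\lambda^2k/\Delta^2\}$. Suppose an estimator achieves $d_{\rm TV}(P,Q)\le\sqrt\varepsilon$ with probability greater than $1/2$ for every $P\in\mathcal M(\mathcal I,\lambda)$. Then $n\ge ck/\varepsilon$.*

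In this range of $\varepsilon$ we have $\Delta^2\le c\lambda^2k/\varepsilon$. Theorem 2 is therefore optimal, up to a factor depending on $\lambda$, for Ising models on every graph with $k\ge100$. The complete family shows that Corollary 3 is optimal. The family of singletons shows that the rate $d/n$ in Section 5.1 is optimal.

## 6. Conclusion

We have shown that thresholding followed by a suitable refit learns bounded-width Ising models at the minimax rate in polynomial time, at every temperature. The same risk bound holds for interactions of any fixed order.

Three questions are not resolved here. First, our constants grow with the width, and we have not optimized them. Second, for dense families of order $r\ge3$ the requirement $n\gtrsim\Delta^2$ is stronger than $n\gtrsim k$. Third, suppose the graph is unknown and has bounded degree, but the couplings may be arbitrarily weak. Then our guarantee is only the $O(d^2/\varepsilon)$ of Corollary 3, and we do not know whether polynomial time allows a nearly linear sample size.

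## Appendix A. Two Inequalities

**Lemma 6 (Variance of a Sum of Scores).** *If $g_i$ does not depend on $x_i$ for each $i$, then*
$$\Big\|\sum_is_ig_i\Big\|^2\le C\sum_i\Big(\|g_i\|^2+\sum_j\|\partial_jg_i\|^2\Big).$$

*Proof.* The diagonal terms satisfy $\mathbb E[s_i^2g_i^2]\le e^{2\lambda}\|g_i\|^2$.

Fix $i\ne j$ and condition on all other coordinates. The law of $(x_i,x_j)$ is $Z^{-1}e^{ax_i+bx_j+Jx_ix_j}$, where $J=\partial_i\partial_jH$. Jensen's inequality gives $Z\ge4$. The local fields are $h_i=a+Jx_j$ and $h_j=b+Jx_i$. Write
$$g_i=\alpha+ux_j,\qquad g_j=\beta+vx_i,\qquad\text{where } u=\partial_jg_i,\quad v=\partial_ig_j.$$
The conditional expectation of $s_ig_is_jg_j$ is
$$\frac1Z\sum_{x_i,x_j}x_ix_je^{-Jx_ix_j}(\alpha+ux_j)(\beta+vx_i)=\frac4Z\big(uv\cosh J-\alpha\beta\sinh J\big).$$

Put $\bar J_{ij}=\sum_{I\supseteq\{i,j\}}|\theta_I|$. Then $|J|\le\bar J_{ij}\le\lambda$ and $\sum_{j\ne i}\bar J_{ij}\le r\lambda$. Also $|\alpha\beta|\le g_i^2+g_j^2+u^2+v^2$ pointwise. Hence
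$$\big|\mathbb E[s_ig_is_jg_j]\big|\le C\big(\|\partial_jg_i\|^2+\|\partial_ig_j\|^2\big)+C\bar J_{ij}\big(\|g_i\|^2+\|g_j\|^2\big).$$
Summing over $i\ne j$ proves the lemma. ∎

**Lemma 7 (Polynomials of Low Degree).**

*(a) If $\deg g\le r$, then $\sum_S\|\partial_Sg\|^2\le C\|g\|^2$.*

*(b) If $g\in\mathcal V_i$, then $\|g\|_\infty\le C\sqrt{\Delta_i}\,\|g\|$.*

*(c) If $g_i\in\mathcal V_i$ for all $i$, then $\|\sum_is_ig_i\|^2\le C\sum_i\|g_i\|^2$.*

*Proof.* Let $\Gamma(g)=\sum_j\|\partial_jg\|^2$. We show by induction on $\nu$ that $\Gamma(g)\le K_\nu\|g\|^2$ whenever $\deg g\le\nu\le r$. We may take $K_0=0$.

Put $W=\sum_js_j\partial_jg$. The function $g-x_j\partial_jg$ does not depend on $x_j$, so
$$\mathbb E[Wg]=\sum_j\mathbb E\Big[\frac{(\partial_jg)^2}{\cosh h_j}\Big]\ge\frac{\Gamma(g)}{\cosh\lambda}.$$
Lemma 6 and the induction hypothesis give $\|W\|^2\le C(1+K_{\nu-1})\Gamma(g)$. The Cauchy–Schwarz inequality completes the induction. Applying this bound repeatedly to the derivatives of $g$ gives (a).

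For (b), let $y\in[-1,1]^d$ and $X\sim P$. Taylor's formula is exact:
$$g(y)=\sum_S\partial_Sg(X)\prod_{j\in S}(y_j-X_j).$$
At most $\Delta_i$ terms are nonzero, because $\mathcal I$ is closed under subsets. Taking expectations gives $|g(y)|\le2^r\sum_S\|\partial_Sg\|$. Now use Cauchy–Schwarz and (a).

Part (c) follows from (a) and Lemma 6. ∎

## Appendix B. Proof of Theorem 2

We may assume that $m\ge C_*q(k+\Delta^2)$, where $C_*=C_*(\lambda,r)$ is chosen last and is as large as needed. In particular, $m$ is large. Define
$$L=q+3\log m,\qquad a_{i,t}^2=\frac{\Delta_i}{m\gamma^{T-t}},\qquad \sigma_t^2=\frac{k}{m\gamma^{T-t}},\qquad \sigma=\sigma_T .$$
The choice of parameters gives, for $0\le t\le T$,
$$m\gamma^{T-t}\ge m^{0.9},\qquad \rho^T\le2m^{-2},\qquad \Delta\le m^{1/2},\qquad a_{i,t}^2\le m^{-0.4},\qquad L\le Cm^{0.05}.\tag{5}$$
Since $\rho=\gamma^{20}$, we also have
$$\sum_{u\le t}\rho^{t-u}a_{i,u}^j\le Ca_{i,t}^j\qquad(j=1,2,3),\tag{6}$$
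and the same holds with $\sigma_u,\sigma_t$ in place of $a_{i,u},a_{i,t}$.

We use two standard results.

- *Bernstein's inequality* (Boucheron, Lugosi and Massart, 2013, Ch. 2). If $\bar Z$ is the mean of $N$ independent copies of $Z$, with $\mathbb EZ^2\le v$ and $|Z|\le b$, then for all $p\ge2$,
$$\big(\mathbb E|\bar Z-\mathbb EZ|^p\big)^{1/p}\le C\big(\sqrt{pv/N}+pb/N\big).\tag{7}$$
- *The matrix Chernoff bound* (Tropp, 2012). Consider $N$ i.i.d. positive semidefinite $n_0\times n_0$ matrices whose expectation is the identity and whose norm is at most $b$. The eigenvalues of their average lie in $[1/2,2]$ except with probability $2n_0e^{-N/(8b)}$.

### The Initial Estimate

Write $\delta_i^t=\hat h_i^t-h_i$, and let $\|\cdot\|_0$ be the norm of $\langle\cdot,\cdot\rangle_0$.

**Lemma 8 (Batch 0).** *With probability at least $1-\frac12e^{-q}$, for every $i$,*
$$\tfrac12\|g\|^2\le\|g\|_0^2\le2\|g\|^2\quad\text{for all }g\in\mathcal V_i,\qquad\text{and}\qquad\|\delta_i^0\|_0^2\le\frac{C(\Delta_i+L)}m.\tag{8}$$

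*Proof.* Let $\phi$ be the vector of an orthonormal basis of $\mathcal V_i$ in $L^2(P)$. Lemma 7(b) gives $|\phi(x)|^2\le C\Delta_i$ for all $x$. Apply the matrix Chernoff bound to $\phi\phi^\top$. The first assertion then fails for some $i$ with probability at most $2rm\,e^{-c\sqrt m}$.

If $|g|_1\le\lambda$, Taylor's theorem gives
$$e^{-x_ig}\ge e^{-x_ih_i}-s_i(g-h_i)+\tfrac12e^{-\lambda}(g-h_i)^2.\tag{9}$$
Since $h_i$ is feasible in Step 3, it follows that
$$\tfrac12e^{-\lambda}\|\delta_i^0\|_0^2\le\zeta_i\|\delta_i^0\|_0+1/m,\qquad\text{where }\zeta_i=\sup\{\widehat{\mathbb E}_0[s_ig]:g\in\mathcal V_i,\ \|g\|_0\le1\}.$$
Condition on the coordinates other than $i$ of all samples in batch 0. This fixes $\|\cdot\|_0$ on $\mathcal V_i$, and the scores are then independent, centered and bounded by $e^\lambda$. Apply Hoeffding's inequality on a $1/2$-net of the unit sphere of size at most $5^{\Delta_i}$. This gives $\zeta_i^2\le C(\Delta_i+L)/m$ except with probability $e^{-L}$. A union bound over $i$ finishes the proof. ∎

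From now on we condition on a batch 0 that satisfies (8). For a function $Z$ of batches $1,\dots,T$, write $[Z]_p=(\mathbb E|Z|^p)^{1/p}$. By Lemma 7(b),
$$\|g\|_\infty\le C_1\sqrt{\Delta_i}\,\|g\|_0\qquad(g\in\mathcal V_i).\tag{10}$$

### Decomposition of the Error

Define operators $A_i$ and $B_i$ on $\mathcal V_i$ by
$$\langle A_ig,g'\rangle_0=\mathbb E[gg'/\cosh h_i],\qquad B_i=\mathrm{Id}-A_i/2.$$
They are self-adjoint for $\langle\cdot,\cdot\rangle_0$. By (8), the eigenvalues of $A_i$ lie in $[1/(2\cosh\lambda),2]$. Hence $B_i$ has operator norm at most $2\rho-1\le\rho$.

By (1),
$$\mathbb E[s_i^t\mid X_{-i}]=-\frac{\delta_i^{t-1}}{\cosh h_i}+\xi_i^t,\qquad|\xi_i^t|\le C|\delta_i^{t-1}|^3.$$
To check the bound on $\xi_i^t$, first suppose $|\delta_i^{t-1}|\le1$. Then clipping is inactive and $|\sinh u-u|\le|u|^3$ applies. Otherwise, use the fact that $s_i^t$ is bounded.

The update (2) therefore takes the form
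$$\delta_i^t=B_i\delta_i^{t-1}+N_i^t+R_i^t,$$
where, for $g\in\mathcal V_i$,
$$\langle N_i^t,g\rangle_0=\tfrac12(\widehat{\mathbb E}_t-\mathbb E_P)[s_i^tg],\qquad\langle R_i^t,g\rangle_0=\tfrac12\mathbb E_P[\xi_i^tg].$$
Split the error as $\delta_i^t=\ell_i^t+z_i^t$, with
$$\ell_i^t=\sum_{u=1}^tB_i^{t-u}N_i^u,\qquad z_i^t=B_iz_i^{t-1}+R_i^t,\qquad z_i^0=\delta_i^0.$$
We call $\ell_i^t$ the *linear part* and $z_i^t$ the *remainder*. By Cauchy–Schwarz and (8),
$$\|R_i^t\|_0\le C\big\|(\delta_i^{t-1})^3\big\|\le C_2\big(\|\ell_i^{t-1}\|_6^3+\|z_i^{t-1}\|_\infty^2\|z_i^{t-1}\|_0\big).\tag{11}$$

### The Linear Part at One Node

Let $\Lambda$ be a fixed linear functional on $\mathcal V_i$ with $|\Lambda(g)|\le\|g\|_\infty$. By (10), $\Lambda=\langle K,\cdot\rangle_0$ for some $K\in\mathcal V_i$ with $\|K\|_0\le C_1\sqrt{\Delta_i}$. Self-adjointness gives
$$\Lambda(B_i^jN_i^t)=\tfrac12(\widehat{\mathbb E}_t-\mathbb E_P)\big[s_i^t\,B_i^jK\big],\tag{12}$$
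and we have
$$\|B_i^jK\|\le C\rho^j\sqrt{\Delta_i},\qquad\|B_i^jK\|_\infty\le C\rho^j\Delta_i.\tag{13}$$

Take $\Lambda$ to be evaluation at a configuration $y$. Whatever the earlier batches are, $|s_i^t|\le e^{\lambda+1}$. So we may apply (7) to each term of $\ell_i^t(y)$, conditionally on the earlier batches. Summing with (6) gives
$$[\ell_i^t(y)]_p\le C\big(\sqrt p\,a_{i,t}+p\,a_{i,t}^2\big)\qquad(p\ge2).\tag{14}$$
Minkowski's inequality for the integral over $y\sim P$ then gives
$$\big[\|\ell_i^t\|_6\big]_p\le C\big(\sqrt p\,a_{i,t}+p\,a_{i,t}^2\big)\qquad(p\ge6).\tag{15}$$

Define the events
$$\mathcal G_t=\big\{\|\ell_i^u\|_6\le C_3\sqrt L\,a_{i,u}\ \text{ for all }i\text{ and all }u\le t\big\}.$$
Note that $\mathcal G_t$ is determined by the first $t$ batches. Use (5), (15) with $p=L$, and Markov's inequality. For a suitable $C_3$,
$$\Pr(\mathcal G_T^c)\le dTe^{-L}\le\tfrac12e^{-q}.\tag{16}$$

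### The Remainder

**Lemma 9 (Uniform Bound on the Remainder).** *On $\mathcal G_t$, for every $i$,*
$$\|z_i^t\|_\infty\le\rho^t+C\sqrt{\Delta_i}\sum_{u<t}\rho^{t-u}\|\ell_i^u\|_6^3\le\rho^t+a_{i,t}.\tag{17}$$

*Proof.* Choose $c_0\le1$ with $C_2c_0^2\le1-\rho$. By (5) and (8), if $C_*$ is large then $C_1\sqrt{\Delta_i}\|z_i^0\|_0\le c_0/2$. In particular $\|z_i^0\|_\infty\le c_0$.

Suppose that $\|z_i^u\|_\infty\le c_0$ for all $u<t$. Then (11) gives
$$\|z_i^{u+1}\|_0\le\rho\|z_i^u\|_0+C_2\|\ell_i^u\|_6^3\qquad(u<t).$$
Iterating and using (10), we obtain
$$\|z_i^t\|_\infty\le\tfrac12c_0\rho^t+C\sqrt{\Delta_i}\sum_{u<t}\rho^{t-u}\|\ell_i^u\|_6^3.$$
On $\mathcal G_t$, by (5) and (6), the last term is at most
$$C\sqrt{\Delta_i}\,L^{3/2}a_{i,t}^3\le Cm^{0.25+0.075-0.4}\,a_{i,t}\le a_{i,t}\le c_0/2.$$
Thus $\|z_i^t\|_\infty\le c_0$, which continues the induction and proves (17). ∎

### The Linear Part Summed over All Nodes

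For $y\in\{-1,1\}^d$ define
$$\Lambda_{i,y}(g)=y_i\int_0^1g(uy)\,du.$$
Then $|\Lambda_{i,y}(g)|\le\|g\|_\infty$ and $\Lambda_{i,y}(\chi_{I\setminus\{i\}})=\chi_I(y)/|I|$. By Step 5, the error in the energy is
$$f(y)=\sum_i\Lambda_{i,y}(\delta_i^T)=\sum_{t=1}^TF_t(y)+Z(y),$$
where
$$F_t(y)=\sum_i\Lambda_{i,y}(B_i^{T-t}N_i^t),\qquad Z(y)=\sum_i\Lambda_{i,y}(z_i^T).$$
Put $F=\sum_t\mathbf 1_{\mathcal G_{t-1}}F_t$. On $\mathcal G_T$ we have $f=F+Z$.

**Lemma 10 (Error at a Fixed Configuration).** *For every $y\in\{-1,1\}^d$ and every $p\ge2$,*
$$[F(y)]_p\le C_4\big(\sqrt p\,\sigma+p\,\sigma^2\big).$$

*Proof.* Let $K_i$ represent $\Lambda_{i,y}$ and put $g_i=B_i^{T-t}K_i$. These functions depend only on batch 0. By (12),
$$F_t(y)=\tfrac12(\widehat{\mathbb E}_t-\mathbb E_P)W,\qquad W=\sum_is_i^tg_i.$$
By (13), $|W|\le C\rho^{T-t}k$.

Clipping is 1-Lipschitz and fixes $h_i$, so $|s_i^t-s_i|\le C\min\{1,|\delta_i^{t-1}|\}$. We bound $\sum_is_ig_i$ by Lemma 7(c), and the differences by Lemma 9. On $\mathcal G_{t-1}$ this gives
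$$\|W\|\le C\rho^{T-t}\sqrt k+C\sum_i\Big(U_i+(\rho^{t-1}+a_{i,t-1})\|g_i\|\Big),\tag{18}$$
where $U_i=\big\|g_i\min\{1,|\ell_i^{t-1}|\}\big\|$.

For every configuration $x$, (14) implies
$$\big[\min\{1,|\ell_i^{t-1}(x)|\}\big]_p\le C\sqrt p\,a_{i,t}.$$
Indeed, this follows directly when $p\,a_{i,t}^2\le1$, and otherwise the left side is at most one. Minkowski's inequality applied to $U_i^2$ now gives $[U_i]_p\le C\sqrt p\,a_{i,t}\|g_i\|$.

Apply (7) to batch $t$, conditionally on the earlier batches, and then take the $p$-th moment over those batches. We use (13), (18) and the bounds
$$\sum_i\frac{\sqrt{\Delta_i}\,a_{i,t}}{\sqrt{m_t}}\le r\sigma_t^2,\qquad\sum_i\frac{\sqrt{\Delta_i}}{\sqrt{m_t}}\le rk.$$
The result is
$$\big[\mathbf 1_{\mathcal G_{t-1}}F_t(y)\big]_p\le C\rho^{T-t}\big(\sqrt p\,\sigma_t+p\,\sigma_t^2+\sqrt p\,k\rho^t\big).$$
Sum over $t$. The first two terms are handled by (6). The third contributes $C\sqrt p\,kT\rho^T\le C\sqrt p\,T/m\le C\sqrt p\,\sigma$. ∎

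### Completion of the Proof

We first bound $Z$. On $\mathcal G_T$, Lemma 9 gives $\max_y|Z(y)|\le d\rho^T+Y_1$, where
$$Y_1=C\sum_i\sqrt{\Delta_i}\sum_{u<T}\rho^{T-u}\|\ell_i^u\|_6^3.$$
Use (15) with $p=3q$, noting that $q\,a_{i,u}^2\le1$. Together with (6), this yields
$$[Y_1]_q\le Cq^{3/2}\sum_i\frac{\Delta_i^2}{m^{3/2}}\le Cq\sigma^2\sqrt{\frac{q\Delta^2}m}\le Cq\sigma^2.$$
Also $d\rho^T\le2\sigma^2$. By Markov's inequality, outside an event of probability $e^{-q}$ we have, on $\mathcal G_T$,
$$\max_y|Z(y)|\le Cq\sigma^2\le\sqrt q\,\sigma\le1.\tag{19}$$
Here we used $q\sigma^2\le1/C_*$.

Next we bound the exponential moments of $F(y)$. Lemma 10, Markov's inequality and $\sqrt p\,\sigma\le1+p\sigma^2$ give
$$\Pr\big(|F(y)|>eC_4(1+2p\sigma^2)\big)\le e^{-p}\qquad(p\ge2).$$
Thus $|F(y)|$ is stochastically dominated by $eC_4(1+2\sigma^2(2+E))$, where $E$ is a standard exponential variable. Choose $C_*$ so that $8eC_4q\sigma^2\le1$. Then $[e^{|F(y)|}]_{2q}\le C$ for every $y$.

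Define
$$Y_2=\sum_yP(y)\big(F(y)^2+q\sigma^2\big)e^{|F(y)|}.$$
By Minkowski's inequality, Cauchy–Schwarz and Lemma 10,
$$[Y_2]_q\le\max_y\big([F(y)]_{4q}^2+q\sigma^2\big)\big[e^{|F(y)|}\big]_{2q}\le Cq\sigma^2.$$
Hence $Y_2\le Cq\sigma^2$ outside an event of probability $e^{-q}$.

Finally, on $\mathcal G_T$, (3) and (19) give $D(P\|Q)\le eY_2\le Cqk/m$. The failure probabilities in Lemma 8, in (16) and in the two bounds above sum to $3e^{-q}$. Since $m\ge cn$, the theorem follows. ∎

## Appendix C. Proof of Theorem 4

By Hoeffding's inequality and a union bound over at most $2d^{2r}$ statistics, the following holds with probability at least $1-e^{-q}$. For all $i$ and all sets $S,S'$ of size less than $r$ that do not contain $i$,
$$\big|\widehat{\mathbb E}_A[s_i\chi_S]\big|\le\tau/4,\qquad\big|(\widehat{\mathbb E}_A-\mathbb E_P)[\chi_S\chi_{S'}]\big|\le\tau.\tag{20}$$
Assume (20) and fix $i$. Put $\delta=\tilde h_i-h_i$, and let $\delta_{\mathcal S}$ be the part of $\delta$ supported on
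$$\mathcal S=\{S\not\ni i:S\cup\{i\}\in\mathcal I_P\}.$$

Since $\partial_S\delta=\sum_{S'\supseteq S}\delta[S']\chi_{S'\setminus S}$, we have
$$|\delta[S]|\le\|\partial_S\delta\|+\sum_{S'\supsetneq S}|\delta[S']|.$$
Multiply by $2^{(r+3)|S|}$ and sum over the at most $\Delta$ members of $\mathcal S$. Each $S'$ has at most $2^r$ proper subsets, and each of them has weight smaller by a factor of at least $2^{r+3}$. Lemma 7(a) therefore gives
$$|\delta_{\mathcal S}|_w\le C\sqrt\Delta\,\|\delta\|+\tfrac18|\delta|_w.\tag{21}$$

The polynomial $h_i$ is feasible in Step 1 and is supported on $\mathcal S$. Hence $|h_i|_w-|\tilde h_i|_w\le2|\delta_{\mathcal S}|_w-|\delta|_w$. Combining this with (9), (20) and (21) yields
$$\tfrac12e^{-\lambda}\widehat{\mathbb E}_A[\delta^2]+\tfrac12\tau|\delta|_w\le C\tau\sqrt\Delta\,\|\delta\|+\tau^2.$$
In particular $|\delta|_w\le C\sqrt\Delta\,\|\delta\|+2\tau$. By (20),
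$$\|\delta\|^2\le\widehat{\mathbb E}_A[\delta^2]+\tau|\delta|_w^2\le C\tau\sqrt\Delta\,\|\delta\|+C\tau\Delta\|\delta\|^2+C\tau^2.$$

Condition (4) makes $\tau\Delta$ as small a multiple of $\sqrt{\eta_n}\le1$ as we wish. It follows that $\|\delta\|\le C\tau\sqrt\Delta$, and then $|\delta|_w\le C\tau\Delta<\sqrt{\eta_n}$.

Thus $|\tilde\theta_I-\theta_I|<\sqrt{\eta_n}$ for all $I$. No set with $\theta_I=0$ passes the threshold, so there is no overestimation. Every maximal member of $\mathcal I_P$ of size at least two passes it, so there is no underestimation. Hence $\widehat{\mathcal I}=\mathcal I_P$.

Batch $A$ is independent of the other batches, and (4) implies $n\ge Cq\Delta^2$. The risk bound now follows from Theorem 2. ∎

## Appendix D. Proof of Theorem 5

In this appendix, norms refer to the uniform distribution $U$ and constants are universal. Put $b=50\sqrt\varepsilon$. For $\omega\in\{-1,1\}^{\mathcal I}$ let
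$$H_\omega=\frac b{\sqrt k}\sum_{I\in\mathcal I}\omega_I\chi_I,$$
and let $P_\omega$ be the corresponding model. Its width is $b\Delta/\sqrt k\le\lambda$, and $\|H_\omega\|_2=b$.

Bonami's inequality states that $\|g\|_p\le(p-1)\|g\|_2$ for $\deg g\le2$ and $p\ge2$ (O'Donnell, 2014, Ch. 9). With Hölder's inequality it gives $\|g\|_1\ge\|g\|_2/9$. It also gives, for small $b$,
$$\|e^{H_\omega}-1-H_\omega\|_2\le\sum_{j\ge2}\frac{(2jb)^j}{j!}\le Cb^2.$$
Therefore $dP_\omega/dU=1+H_\omega+O(b^2)$ in $L^2(U)$, and $D(P_\omega\|U)\le4b^2$.

The Varshamov–Gilbert lemma provides at least $e^{k/8}$ sign vectors with pairwise Hamming distance at least $k/4$. For two of them, $\|H_\omega-H_{\omega'}\|_2\ge b$. Hence
$$d_{\rm TV}(P_\omega,P_{\omega'})\ge b/18-Cb^2>2\sqrt\varepsilon.$$
An estimate within $\sqrt\varepsilon$ of the truth thus identifies $\omega$. By Fano's inequality, the average probability of identification is at most $8(4nb^2+\log2)/k$. This is less than $1/2$ when $k\ge100$ and $n\le k/(100b^2)$. ∎
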